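\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\CC}{{\bf C}}
\newcommand{\PP}{{\bf P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\wt}{\mathop{\rm wt}}
\newcommand{\Eu}{{\sf E}}

\title[Constant periods and Coleman's conjecture]{Constant periods and Coleman's conjecture for nondegenerate CM Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a family of curves of genus $g\geq 8$ with $g-2$ independent holomorphic differentials of constant periods is isotrivial. It follows that for $g\geq 8$ no Shimura variety of positive dimension defined by a commutative algebra of endomorphisms lies generically in the Jacobi locus. It also follows that Coleman's conjecture holds for $g\geq 8$ for CM Jacobians without repeated factors and without exceptional Hodge classes of codimension two, in particular for all nondegenerate CM types. All three statements fail in genus seven.
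\end{abstract}

\maketitle

Coleman conjectured that in each genus $g\geq 4$ only finitely many curves have a Jacobian with complex multiplication. De Jong and Noot \cite{dJN} disproved this for $g=4,6$. One of their examples, $y^5=x(x-1)(x-t)$, is the Shimura curve for which van Geemen and Sch\"utt \cite{GS} found an explicit model. They obtain it by deforming an abelian fourfold together with an automorphism, and the deformations turn out to be Jacobians. Such examples are known up to genus seven \cite{M10}. The Coleman--Oort conjecture predicts that from genus eight on no Shimura variety of positive dimension lies generically in the Jacobi locus, see \cite{MO}.

A recent preprint of J.~Chen \cite{Ch} proves this for $g\geq 1000$. In the range $g\geq 8$ it is known for special kinds of curves, such as hyperelliptic curves \cite{LZ,M22} and complete families of cyclic covers of $\PP^1$ \cite{M10}. It is also known for Hilbert modular varieties \cite{dJZ}, which leads to finiteness for Weyl CM fields \cite{CO}.

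In this paper we reach the conjectured bound $g\geq 8$ without any condition on the curves. We exclude all Shimura varieties, of any dimension, which are defined by a commutative algebra of endomorphisms. The endomorphisms need not come from automorphisms of the curve. We also prove Coleman's conjecture for a class of CM Jacobians which contains all nondegenerate ones. For this class eight is the exact threshold. We do not prove the full conjecture for $8\leq g<1000$, see \ref{rem}.

Both results follow from a local theorem: for $g\geq 8$, the flat unitary summand of the Hodge bundle of a non-isotrivial family has rank at most $g-3$. Bounds for this rank go back to Xiao \cite{X}, and K.~Chen, Lu and Zuo \cite{CLZ} applied them to Shimura curves. These bounds use slope inequalities, so they need an algebraic base, and they exclude rank $g-2$ only beyond genus twelve (cf.\ \cite[Prop.~2.1]{Ch}). Barja, Gonz\'alez-Alonso and Naranjo \cite{BGN}, and Gonz\'alez-Alonso, Stoppino and Torelli \cite{GST}, bound the rank by $g$ minus the Clifford index. This leaves the curves of Clifford index at most two, and they are our subject. Deformations of rank one and two of such curves were studied in \cite{BPZ,CFP}.

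As in these papers, we start from wedge products of one-forms on the total space, an idea of Collino and Pirola \cite{CP}, and from the argument of Castelnuovo and de Franchis. This gives a foliation of the total space. We then write its Bott connection as a polynomial vector field, and we show that this vector field cannot preserve the equations of the curves. Most of the work is in genus eight.

\section{Constant periods and Shimura varieties}

\subsection{Theorem}\label{main}
{\sl Let $\cX\to\Delta$ be a holomorphic family of smooth projective curves $C_t$ of genus $g\geq 8$ over a disc. Suppose that $g-2$ independent horizontal classes in $H^1(C_t,\CC)$ are of type $(1,0)$ for all $t$. Then all the $C_t$ are isomorphic.}

\medskip

The proof occupies Sections \ref{forms}--\ref{sextic}. We give the applications first.

\subsection{Totally geodesic discs}\label{discs}
Let $J$ be the Jacobian of a smooth curve of genus $g\geq 8$. In the bounded model of Siegel space centred at $J$, a point is a symmetric map $\xi:H^{1,0}(J)\to H^{0,1}(J)$, and its space of holomorphic forms is the graph of $\xi$. A complex totally geodesic submanifold $Z$ through $J$ is the intersection of this domain with a linear space. Each branch of a Shimura subvariety is of this kind \cite{M98}.

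{\sl If $Z$ has a tangent vector $\xi$ of rank one or two at $J$, then $Z$ is not contained in the closure of the Jacobi locus.}

Indeed, $Z$ contains the points $t\xi$, and at all of them $\ker\xi$ consists of holomorphic forms. The Jacobi locus is open in its closure. So otherwise some small disc of these points would be the period map of a family contradicting Theorem \ref{main}.

\subsection{Corollary}\label{pel}
{\sl Let $(J,\Theta)$ be the Jacobian of a smooth curve of genus $g\geq 8$, and let $R\subset{\rm End}(J)\otimes\QQ$ be a commutative subalgebra which is stable under the Rosati involution. If $(J,\Theta,R)$ is not rigid, then its general deformation is not a Jacobian.}

\medskip

The algebra $R$ is semisimple, so $H^{1,0}(J)$ has a basis of eigenvectors $\omega_i$. The deformation space is totally geodesic. Its tangent space consists of the symmetric forms $\xi$ with $\xi(r\omega,\omega')=\xi(\omega,r'\omega')$ for $r\in R$, where $r'$ is the Rosati image of $r$. These equations only say that certain entries $\xi(\omega_i,\omega_j)$ vanish. So the tangent space is spanned by forms of rank at most two, and \ref{discs} applies. \qed

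\subsection{CM points}
A Hodge class is called exceptional if it is not a polynomial in divisor classes. We consider the following condition on a CM abelian variety $J$:
\begin{itemize}
\item[$(*)$] ${\rm End}(J)$ is commutative, and $H^4(J,\QQ)$ contains no exceptional Hodge class.
\end{itemize}
It holds if $J$ is nondegenerate, that is, if its Hodge group has dimension $\dim J$. We do not require $J$ to be simple.

\subsection{Theorem}\label{cm}
{\sl For each $g\geq 8$, only finitely many smooth complex curves of genus $g$ have a CM Jacobian which satisfies $(*)$.}

\medskip

Suppose there are infinitely many. By the Andr\'e--Oort conjecture, proved by Tsimerman \cite{Ts}, one of these Jacobians $J$ lies on a Shimura subvariety $Z$ of positive dimension in the closure of the Jacobi locus. The Hodge group of $J$ is a torus, and it preserves the tangent space of $Z$. Let $\chi_1,\ldots,\chi_g$ be its characters on an eigenbasis $\omega_i$ of $H^{1,0}(J)$. The $2g$ characters $\pm\chi_i$ are distinct because ${\rm End}(J)$ is commutative.

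Suppose that $\chi_i+\chi_j=\chi_k+\chi_l$ with $\{i,j\}\neq\{k,l\}$. The Galois conjugates of the Hodge cocharacter span the rational cocharacters, and each $\chi_i$ takes the values $\pm1$ on them. Hence the four indices are distinct. Then $\omega_i\wedge\omega_j\wedge\bar\omega_k\wedge\bar\omega_l$ is invariant and is not a polynomial in divisor classes, contrary to $(*)$.

So the weights on $S^2H^{1,0}(J)^\vee$ have multiplicity one. The tangent space of $Z$ therefore contains a monomial, which has rank at most two. This contradicts \ref{discs}. \qed

\subsection{Genus seven}
The Jacobians of the curves $y^9=x(x-1)(x-t)$ are dense in a Shimura curve \cite{M10}. The eigenspaces $H_k\subset H^1$ of the automorphism of order nine have Hodge numbers $(2,0)$ for $k=7,8$, $(1,0)$ for $k=6$ and $(1,1)$ for $k=4,5$. So five classes stay holomorphic, and \ref{main} and \ref{pel} fail for $g=7$.

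Theorem \ref{cm} fails as well. The Shimura curve belongs to a quaternion algebra over the real subfield $F$ of $\QQ(\zeta_9)$, and every totally imaginary quadratic extension $L/F$ in this algebra gives CM points. At such a point the characters on $H_k$, $3\nmid k$, are $c_k\pm\lambda_k$. Here $c_{-k}=-c_k$, and $\lambda_k\neq0$ depends only on $\pm k$.

Choose $L$ such that, of the three primes of $F$ over some prime $p\equiv1\bmod 9$, one is inert and two split. There are infinitely many such $L$. The Galois group can then change the sign of one $\lambda_k$ and fix everything else. So the $\lambda_k$ cancel in pairs in any relation between the characters. A failure of $(*)$ would therefore give $c_k=0$, or $c_k=\pm c_l$ with $l\neq\pm k$. But $c_k$ vanishes on a conjugate of the Hodge cocharacter exactly when the conjugation takes $k$ to $\pm4$. Thus $(*)$ holds.

\subsection{Remark}\label{rem}
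By \ref{discs}, a counterexample to the Coleman--Oort conjecture with $g\geq 8$ can have no tangent vector of rank one or two at a Jacobian. Our method says nothing about such Shimura varieties, for instance about curves of Mumford type.

\section{One-forms on the total space}\label{forms}

\subsection{The set-up}
From now on $\cX\to\Delta$ is a counterexample to Theorem \ref{main}, and $C$ is a very general fibre, with canonical bundle $K$. We freely replace $\Delta$ by a smaller disc. Thus the line bundles, sections and automorphisms that we find on $C$ extend to $\cX$, and multiplicities and singularity types do not depend on $t$. We use the same notation on $C$ and on $\cX$. A {\em scalar} is a function of $t$, and a dot denotes $\partial_t$.

Let $\cE=\Omega^1_{\cX}|_C$. There is an exact sequence
$$
0\longrightarrow\cO_C\,dt\longrightarrow\cE\longrightarrow K\longrightarrow0,
$$
and we identify $\wedge^2\cE$ with $K$ by $dt\wedge\omega\mapsto\omega$. Let $W\subset H^0(K)$ be the image of $H^0(\cE)$.

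A differential with constant periods can be integrated from a section of $\cX\to\Delta$, so it extends to a closed holomorphic form on $\cX$. Hence $\dim W\geq g-2$. If equality holds, every holomorphic one-form $s$ on $\cX$ is a combination of these closed forms and $dt$ with scalar coefficients. Therefore
\begin{equation}\label{flat}
ds\in W\quad\mbox{for all }s\in H^0(\cE)\qquad(\mbox{if }\dim W=g-2).
\end{equation}

For a line subbundle $N\subset\cE$ we write $D=\cE/N=K-N$, and $\sigma\in H^0(D)$ for the image of $dt$. The map $N\to K$ is multiplication by $\sigma$.

\subsection{Lemma}\label{cdf}
{\sl A space of closed holomorphic one-forms on $\cX$ which injects into $H^0(K)$, and on which the wedge product vanishes, has dimension at most $(g+1)/2$. Hence for every $N$ the image of $H^0(\cE)$ in $H^0(D)$ has dimension at least two.}

\medskip

We may assume that there are two independent forms, with ratio $y$. Every form in the space is $h\,dy$, where $h$ is locally a function of $y$. So the algebraic relations between $y$ and the $h$'s on $C_t$ do not depend on $t$. The forms are therefore pulled back from a fixed curve. The map from $C_t$ to this curve has degree at least two, since the family is not isotrivial, and Riemann--Hurwitz gives the bound.

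If $H^0(\cE)=\CC\,dt+H^0(N)$, we can subtract scalar multiples of $dt$ from our $g-2$ closed forms so that they lie in $N$. This contradicts the bound. \qed

\subsection{Lemma}\label{chern}
{\sl If $L$ is a line bundle on $\cX$ with $\deg L|_C\neq0$, then $dt$ is not in the image of $H^0(L)\otimes H^0(\cE(-L))\to H^0(\cE)$.}

\medskip

Let $c\in H^1(C,\cE)$ be the restriction of the Atiyah class of $L$. A section $\tau$ of $L$ on $\cX$ kills $c$, because $\tau c$ is the coboundary of the local differentials of $\tau$. So the wedge product with $c$ vanishes on the image. But $c\wedge dt\in H^1(K)$ is a non-zero multiple of $\deg L|_C$. \qed

\subsection{Pencils}\label{pencils}
Let $P=H^0(A)=\langle u,w\rangle$ be a base point free pencil of degree $k$, defining $\pi:C\to\PP^1$. We write $S^m$ for $S^mP$. By Lemma \ref{chern}, $dt$ generates a direct summand $\cO$ of $\pi_*\cE$. By duality $\pi_*\cE\cong(\pi_*\cE)^\vee(-2)$, so at most $k$ of its $2k$ summands have degree $\geq0$. Thus there are $e_i\in H^0(\cE(-m_iA))$ with
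\begin{equation}\label{split}
H^0(\cE)=\CC\,dt\oplus S^{m_1}e_1\oplus\ldots\oplus S^{m_\rho}e_\rho,\qquad\rho\leq k-1.
\end{equation}

Let $\varrho=w\,du-u\,dw\in H^0(\cE(2A))$. If $\dim W=g-2$, then \eqref{flat} gives
\begin{equation}\label{wron}
\varrho\wedge\varepsilon=w\,d(u\varepsilon)-u\,d(w\varepsilon)\in P\cdot W\qquad\mbox{for all }\varepsilon\in H^0(\cE(-A)).
\end{equation}

\subsection{The Bott connection}\label{bott}
Suppose $\sigma\neq0$. For a function $\phi$ on $\cX$ let $\nabla\phi$ be the image of $d\phi$ in $D$. For a local section $s$ of $N$ let $\nabla s=ds$, a section of $K=N+D$. Then $\nabla(\phi s)=\phi\nabla s+s\nabla\phi$ and $\nabla t=\sigma$. Thus $v=\nabla/\sigma$ is a meromorphic vector field with $v(t)=1$.

Near a zero of $\sigma$ we can choose coordinates with
\begin{equation}\label{pole}
\sigma=x^k,\qquad\nabla=x^k\partial_t+(\mbox{unit})\,\partial_x .
\end{equation}
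So if a section of $N$ vanishes to order $j\geq1$ along $x=0$, then its image under $\nabla$ vanishes to order exactly $j-1$.

\subsection{Lemma}\label{poly}
{\sl Let $0\neq e\in H^0(N-jA)$, $j\geq1$, and suppose that $\sigma$ is divisible by some $w\in P$. Then $\nabla(eS^j)$ is not contained in $\sigma eS^j$.}

\medskip

The function $y=w/u$ is the ratio of $eu^{j-1}w$ and $eu^j$. So otherwise $v(y)$ would be a polynomial in $y$. By \eqref{pole}, it has a pole along $w=0$. \qed

\subsection{Homogeneous coordinates}\label{div}
Let $e$ be as in Lemma \ref{poly} and suppose that $D$ is a multiple of $A$. Dividing by $e$, we view sections of $N$ and $K$ as meromorphic sections of multiples of $A$. Then $\nabla$ extends to a derivation of the graded algebra of all such sections. For $\tau\in P$ we have $\nabla(e\tau^j)=j\tau^{j-1}e\nabla\tau$, and $e\nabla\tau$ is holomorphic.

In Sections \ref{trig} and \ref{tetra} such sections $x_i$ map $C$ birationally onto a weighted complete intersection $f_k=0$. The derivation lifts to the polynomial ring, with $\nabla f_k=\sum h_{kl}f_l$, and canonical forms correspond to polynomials by the Poincar\'e residue. In this situation
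\begin{equation}\label{diver}
\partial_t\sigma+\sum_i\frac{\partial(\nabla x_i)}{\partial x_i}-\sum_kh_{kk}\quad\mbox{is a scalar multiple of }\sigma .
\end{equation}
To see this, let $\mu$ be the residue of $dt\wedge dx/\prod f_k$ on the cone over $\cX$, and let $\Eu$ be the Euler field. After $\mu$ is multiplied by a suitable scalar, a section $h$ of $N$ is the one-form $h\,\iota_\nabla\iota_{\Eu}\mu$. By Cartan's formula its differential is $(\nabla h+h\,{\rm div}_\mu\nabla)\,\iota_{\Eu}\mu$. So ${\rm div}_\mu\nabla=0$, which is \eqref{diver}.

\section{Reduction to three cases}

\subsection{Proposition}\label{cases}
{\sl Either $C$ is trigonal, or $\dim W=g-2$ and there is a subbundle $N\subset\cE$ for which one of the following holds:
\begin{enumerate}
\item $|D|$ is a base point free pencil of degree four;
\item $g=8$, $|D|$ maps $C$ birationally onto a plane sextic, and $\cE=N\oplus D$.
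\end{enumerate}}

\medskip

The proof is given in \ref{cliff}--\ref{maxN}. By \eqref{split} and Lemma \ref{cdf}, $C$ is not hyperelliptic. We assume that it is not trigonal either, so its Clifford index is at least two.

\subsection{The Clifford index}\label{cliff}
The decomposable elements of $\wedge^2H^0(\cE)$ form a cone of dimension at least $2g-5>g$. So a non-zero one maps to zero in $H^0(K)$, and there is a subbundle $N$ with $h^0(N)\geq2$. For every such $N$ we have $h^0(D)\geq2$ by Lemma \ref{cdf}, and
$$
{\rm Cliff}(N)=g+1-h^0(N)-h^0(D)\leq g+1-h^0(\cE)\leq2 .
$$
So equality holds throughout. Hence $\dim W=g-2$, all sections of $D$ lift to $\cE$, and $N$, $D$ are base point free. The extension class in $H^0(2D)^\vee$ kills the products of sections of $D$. So $\cE=N\oplus D$ whenever $S^2H^0(D)\to H^0(2D)$ is onto.

The curve is not bielliptic. Otherwise there would be $g-3$ independent anti-invariant closed forms, whose wedge products lie in the line of invariant differentials. If one product $s_1\wedge s_2$ were non-zero, then $s\mapsto(s\wedge s_1,s\wedge s_2)$ would be injective, and $g-3\leq2$. So all products vanish, which contradicts Lemma \ref{cdf}.

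It follows that a base point free $g^h_{2h+2}$ with $h\geq2$ is birational: otherwise $C$ would be a double cover of a curve of genus at most one, or a triple cover of a conic. If moreover $2h+2\leq g-1$, Castelnuovo's bound \cite[III.2]{ACGH} leaves two possibilities. Either the image is a plane sextic and $g\leq10$, or $g=9$ and it is a complete intersection of type $(2,4)$ in $\PP^3$. In both cases $S^2H^0\to H^0$ of the double of the series is onto. For the sextic this holds because the adjoint ideal $I$ has colength $10-g\leq 2$.

\subsection{A subbundle of maximal degree}\label{maxN}
Choose $N$ of maximal degree with $h^0(N)\geq2$. We claim that $\deg N\geq8$.

Suppose $C$ has a pencil $A$ of degree four. By \eqref{split}, $h^0(\cE(-A))=g-2-\rho\geq3$. So for each $x\in C$ some subbundle $N'$ contains $A+x$. If $\deg N'<8$, then $N'=A+x+x'$ is a $g^2_6$, and $|K-A|$ does not separate $x$ and $x'$. This cannot happen for general $x$, as $|K-A|$ is birational. If there is no such pencil, $C$ is a smooth plane sextic. If then $N=\cO(1)$, the quotient $\cO(2)$ splits off and has larger degree. This proves the claim.

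Thus $D$ is a $g^1_4$, a $g^2_6$ or a $g^3_8$, and in the last two cases $\cE=N\oplus D$. For a $g^3_8$ we have $N\cong D$. For a $g^2_6$ we have $H^0(N)=I_2$ and $H^0(N-D)=I_1$, and $I_1$ generates $I_2$ if $g=9,10$. In these cases $H^0(\cE)=H^0(D)\cdot H^0(\cE(-D))$, contrary to Lemma \ref{chern}. \qed

\section{Trigonal curves}\label{trig}

\subsection{The splitting type}
Let $A$ be the trigonal pencil. By Lemma \ref{cdf}, we have $\rho=2$ in \eqref{split} and $F=e_1\wedge e_2\neq0$. This is a section of $K-(m_1+m_2)A$, and $m_1+m_2=\dim W-2\geq g-4$. As $g\geq8$, degrees force $m_1+m_2=g-4$ and $g\leq10$. So \eqref{flat} holds and $F$ has $10-g$ zeros. Moreover $H^0(K)=S^{g-4}F\oplus S^2F'$ for a section $F'$ of $K-2A$.

Let $\alpha_i$ be the image of $e_i$ in $K-m_iA$, with $m_1\geq m_2$. Then $W=S^{m_1}\alpha_1\oplus S^{m_2}\alpha_2$. A rank one subsheaf of $\pi_*K$ has at most $g-3$ sections, so the $\alpha_i$ are independent over the function field of $\PP^1$. We have $\alpha_1=qF$ with $q\in S^{m_2}$, after a change of basis if $m_1=m_2=2$. The coefficient of $F'$ in $\alpha_2$ is then a non-zero form of degree $2-m_2$.

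Let $N$ be the subbundle generated by $e_1$. The zero divisor of $e_1$ is contained in that of $F$, so $\sigma$ is $q$ times a factor of $F$. If $m_2=0$, then $\deg D\leq2$ and $h^0(D)=1$, contrary to Lemma \ref{cdf}.

Suppose $m_1>m_2+1$. For general $\tau\in P$, the coefficient of $F'$ in $\nabla(\tau^{m_1}e_1)\in W$ is a quadratic form. It is divisible by $\tau^{m_1-1}$ and by a fixed form of degree $2-m_2$, so it is zero. Then $\nabla(S^{m_1}e_1)\subset S^{m_1}\alpha_1$, contrary to Lemma \ref{poly}.

This leaves $m_2=2$ and $m_1=j:=g-6$, with $g=8$ or $9$.

\subsection{The vector field}
Now $\alpha_2$ has no common zero with $F$. The relation $F\,dt=\pm(\alpha_2e_1-\alpha_1e_2)$ shows that $F$ divides $e_1$. So $D=2A$, $\sigma=q$, and \ref{div} applies with $e=F$. Put $X=\alpha_2/F$, of weight $j$. Then $H^0(N)=S^j\oplus\CC X$ and $W=qS^j\oplus XS^2$. The curve has an equation
$$
f=a_0X^3+a_1X^2+a_2X+a_3,\qquad\deg a_0=10-g .
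$$
The forms $q$ and $a_3$ are coprime, since $\alpha_1,\alpha_2$ have no common zero where $F\neq0$.

Applying \eqref{flat} to $\tau^j$ and $X$ we get
$$
\nabla=q\,\delta+X\,L+(X\ell+q\ell')\,\partial_X .
$$
Here $\ell,\ell'$ are binary forms, $\delta-\partial_t$ is a linear vector field in $u,w$, and $L$ is a vector field in $u,w$ which is constant if $g=9$ and linear if $g=8$.

By adjunction, the image of $\varrho$ in $K+2A$ is a scalar multiple of $F\partial_Xf$. We have $\varrho\wedge e_1=F(w\nabla u-u\nabla w)$. By \eqref{wron}, $\varrho\wedge e_2=F\psi$, where $\psi$ is a combination of $X$ and $q$ with binary forms as coefficients. The Pl\"ucker relation for $\varrho,dt,e_1,e_2$ now gives, up to a scalar,
$$
\partial_Xf=X(w\nabla u-u\nabla w)\pm q\psi .
$$
Hence $a_1=qp$ and $a_2=q^2r$ for forms $p,r$, and $a_0$ is a scalar multiple of $wLu-uLw$.

We have $\nabla f=hf$ with $h$ of degree two. As $q,a_3$ are coprime, $h$ lies in the ideal $(X,q)$. After rescaling $f$ we get $\nabla f=cXf$ for a scalar $c$, with $c=0$ if $g=9$. The coefficients of $X$ and $1$ give
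\begin{equation}\label{modq}
(L-c)a_3\equiv0,\qquad\delta a_3\equiv0\pmod{q^2}.
\end{equation}

\subsection{Genus nine}
We may take $L=\partial_u$. By \eqref{modq}, the constant vector fields $L$ and $[\delta,L]$ both kill $a_3$ at a root of $q$. Since $a_3\neq0$ there, they are proportional by Euler's formula. So $L\delta w=0$, and $w$ divides $\nabla w$.

Modulo $w$, the term of $f$ of highest degree in $X$ is a multiple of $X^iu^{10-3i}$. Then $\nabla f$ contains the term $X^{i+1}u^{9-3i}$, although $\nabla f=0$. So $g=8$.

\subsection{Genus eight: degenerate positions}
By \eqref{diver}, $c={\rm tr}\,L$ and $\ell\equiv-\delta q\bmod q$. The coefficient of $X^3$ in $\nabla f=cXf$ gives
\begin{equation}\label{X3}
(L-c)a_1+q\,\delta a_0+3\ell a_0=0 .
\end{equation}

Suppose $a_0=w^2$. Then $w\nmid a_1$, since $C$ is smooth on its scroll. We may assume that $L=\frac c2\Eu+w\partial_u$. Reading \eqref{X3} modulo $w$ gives $c=0$, and reading it modulo $w^2$ gives $w\nmid\delta w$. So $[\delta,L]w$ is a non-zero multiple of $w$. Then $L$ and $[\delta,L]$ are independent at the roots of $q$, which contradicts \eqref{modq} as before.

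So we may take $a_0=uw$ and, after rescaling $X$, $Lu=\frac{c+1}2u$ and $Lw=\frac{c-1}2w$. Put $\kappa=-3c$. Suppose $w$ divides $\nabla w$, and let $X^iu^{8-2i}$, $i\leq2$, be the top term of $f$ modulo $w$. Then $(4-i)(c+1)=c$. By symmetry we obtain
\begin{equation}\label{ends}
w\mid\nabla w\;\Rightarrow\;\kappa\in\{4,\tfrac92,6\},\qquad
u\mid\nabla u\;\Rightarrow\;-\kappa\in\{4,\tfrac92,6\}.
\end{equation}

We dehomogenise by $uw=1$. Forms of even degree become Laurent polynomials in $\eta=u/w$. Let $\partial=\eta\partial_\eta$, and let $q_0$ be the constant term of $q$. Write
$$
m=\delta\eta/\eta=m_+\eta+m_0+m_-\eta^{-1}.
$$
On forms of degree eight, $L-c$ and $\delta$ act as
$$
\cD=\partial-\kappa,\qquad\partial_t+m\cD-\gamma,\qquad\mbox{with }\gamma=4\partial m-\kappa m+\mbox{scalar}.
$$
Their commutator is $\partial\gamma-\dot\kappa-(\partial m)\cD$. By \eqref{modq}, the quadratic form corresponding to $\partial\gamma-\dot\kappa$ vanishes at the roots of $q$, and to order three at a double root. Thus
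\begin{equation}\label{nu}
\partial\gamma-\dot\kappa=(4-\kappa)m_+\eta-\dot\kappa+(4+\kappa)m_-\eta^{-1}=\nu q
\end{equation}
for a scalar $\nu$, and $\nu=0$ if $q$ is a square.

If $m_+=0$, then $w\mid\nabla w$, and similarly for $m_-$. So $\nu=0$ would give both $\kappa>0$ and $\kappa<0$, by \eqref{ends} and \eqref{nu}. Hence $\nu\neq0$ and $q$ has simple roots. If $w\mid q$, then $\dot\kappa=0$ by \eqref{ends}, so $q_0=0$ and $q$ is a square. The same holds for $u$. Thus $q$ is prime to $uw$.

\subsection{Genus eight: the equations}
Rescale $\eta$, $q$, $X$ and change the parameter $t$ so that $q=\eta+q_0+\eta^{-1}$ and $\nu=1$. Let $a,b$ be the coefficients of $\eta,\eta^{-1}$ in $p/3$, and put $n=m-p/3=n_+\eta+n_0+n_-\eta^{-1}$. The extreme coefficients of \eqref{X3} give $m_+=(6-\kappa)a$ and $m_-=(6+\kappa)b$. Therefore
$$
a=\frac1{(4-\kappa)(6-\kappa)},\quad b=\frac1{(4+\kappa)(6+\kappa)},\quad n_+=(5-\kappa)a,\quad n_-=(5+\kappa)b .
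$$
Modulo $q$, equation \eqref{X3} says that $q\mid\delta'q$, where $\delta'=\partial_t+n\partial$. Together with \eqref{nu} this means
\begin{equation}\label{ode}
\dot\kappa=-q_0,\qquad2\dot q_0=(n_+-n_-)(4-q_0^2),\qquad2n_0=(n_++n_-)q_0 .
\end{equation}

Make $f$ monic, which changes only the scalar term of $\gamma$. Put $x=X/q+p/3$ and write $G=f/q^3=x^3-3Ux+Q$. Here
$$
U=\frac{p^2}9-\frac r3=a^2\eta^2+U_1\eta+U_0+U_{-1}\eta^{-1}+b^2\eta^{-2},\qquad
Q=\frac{2p^3}{27}-\frac{pr}3+\frac{a_3}{q^3}.
$$
The vector field $v$ is $\delta'+x\partial$ plus a multiple of $\partial_x$, and $v(G)=-(\Lambda x+\Gamma)G$ with
$$
\Lambda=3\,\partial q/q-\kappa,\qquad\Gamma=3\,\delta'q/q-\kappa n-\gamma .
$$
Reducing this identity modulo $\partial_xG=3(x^2-U)$ we get
\begin{equation}\label{sys}
(\partial+\Lambda)Q=3\delta'U+2\Gamma U,\qquad(\delta'+\Gamma)Q=3U\partial U+2\Lambda U^2 .
\end{equation}
We expand these at $\eta=0,\infty$ and at the roots $\eta_1$, $\eta_2=1/\eta_1$ of $q$.

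At $\infty$ let $\varpi=\sqrt U=a\eta+U_1/2a+\ldots$. Then $Q=2\varpi^3+O(\eta)$, and the first equation gives $3\delta'\varpi/\varpi+\Gamma-3\partial\varpi-\Lambda\varpi=O(\eta^{-1})$. Let $\Gamma_0$ be the constant term of $\Gamma$. Taking constant terms, here and likewise at $0$, we find
\begin{equation}\label{inf}
\begin{aligned}
(9-2\kappa)(U_1/a+3q_0a)&=3n_0+\Gamma_0,\\
(9+2\kappa)(U_{-1}/b+3q_0b)&=3n_0-\Gamma_0 .
\end{aligned}
\end{equation}

Next let $h=q^3Q$ and $\cT=\delta'-\kappa n-\gamma$. By \eqref{sys},
$$
\cD h\equiv0\pmod{q^3},\qquad\cT h=3q^3U\partial U+2q^2U^2(3\partial q-\kappa q).
$$
Since $[\cT,\cD]=q-(\partial n)\cD$, we have $qh\equiv-\cD\cT h\bmod q^3$, that is,
\begin{equation}\label{h}
h\equiv-12U^2(\partial q)^2-qU\,(21\,\partial U\partial q+6U\partial^2q-12\kappa U\partial q)\pmod{q^2}.
\end{equation}
In particular $U(\eta_i)\neq0$, because $h(\eta_i)=a_3(\eta_i)$. At $\eta_i$ both $\cD h$ and $\cT h$ vanish. With \eqref{h} this yields
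\begin{gather}
15\,\partial U=(8\kappa+10q_0/\partial q)\,U\qquad\mbox{at }\eta_1\mbox{ and }\eta_2,\label{root}\\
d\log\frac{U(\eta_1)}{U(\eta_2)}=\kappa\,d\log\eta_1+(\eta_1-\eta_2)\,dt.\label{ratio}
\end{gather}

\subsection{Genus eight: the case $q_0\neq0$}
By \eqref{ode}, $\kappa$ is not constant and $(q_0^2-4)^2(16-\kappa^2)(36-\kappa^2)$ is a non-zero complex number. So $(\kappa,\eta_1)$ traces an arc of an irreducible algebraic curve. Take a place of this curve with $\kappa=4$. We may number the roots so that $\eta_1\to\infty$ there. Then $q_0\sim-\eta_1$, $a$ has the order of $\eta_1^4$, and $b$ is a unit.

The two equations \eqref{root} and the sum of the equations \eqref{inf} form a linear system for
$$
z_1=U_1/(a^2\eta_1),\qquad z_0=U_0/a^2,\qquad z_{-1}=U_{-1}\eta_1/a^2,
$$
with coefficients in the function field of the curve. At our place the suitably scaled system specialises to
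$$
7z_1=8,\qquad27z_1+42z_0+57z_{-1}=0,\qquad z_{-1}=0 .
$$
This is non-singular. So the $U_i$ are rational functions on the curve, and $U(\eta_1)\sim\frac{15}7a^2\eta_1^2$, $U(\eta_2)\sim\frac{20}{49}a^2$.

As $dt=d\kappa/(\eta_1+\eta_2)$, equation \eqref{ratio} is an identity of rational differentials. At our place the residue of the left side is twice the residue of $d\log\eta_1$, and that of the right side is four times it. This is a contradiction.

\subsection{Genus eight: the case $q_0=0$}
Now $\eta_{1,2}=\pm i$, and \eqref{ode} gives $n_+=n_-$, that is, $\kappa(\kappa^2-26)=0$. From \eqref{root} and \eqref{inf} we get
$$
(15-8\kappa)U_1+(15+8\kappa)U_{-1}=0,\quad
(9-2\kappa)(5-\kappa)U_1+(9+2\kappa)(5+\kappa)U_{-1}=0 .
$$
The determinant is $-2\kappa(75+16\kappa^2)$. So if $\kappa\neq0$, then $U(i)=U(-i)$, contrary to \eqref{ratio}.

Thus $\kappa=0$, $a=b=1/24$ and $U_{-1}=-U_1$. Take $t/24$ as the new parameter, so that $\nu=24$, and put $z=\eta-\eta^{-1}$. For scalars $y,s$ we then have
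$$
q^2=z^2+4,\quad\delta'=\partial_t+5q^2\partial_z,\quad U=z^2+yz+s,\quad\Gamma=9(y-z),\quad\gamma=24z-9y .
$$
By \eqref{sys}, $h$ is a polynomial in $z$ with $\partial_zh=q^2(3\delta'U+2\Gamma U)$. Modulo $z^2+4$ we have $h\equiv2U^2$ by \eqref{h}, and $\dot h\equiv\gamma h$. So $2\dot U\equiv\gamma U$, which means
$$
\dot y=12s-48-\tfrac92y^2,\qquad\dot s=-\tfrac92ys-30y .
$$
Integrating $\partial_zh$, we find that the odd part of $h$ is $(12s-112)yz$ modulo $z^2+4$. The odd part of $2U^2$ is $(4s-16)yz$. Hence $y(s-12)=0$. If $s=12$, then $0=\dot s=-84y$. So $y=0$ in any case, and then $s=4$. But now $U$ vanishes at the roots of $q$.

This contradiction shows that $C$ is not trigonal.

\section{Pencils of degree four}\label{tetra}

\subsection{The scrollar invariants}
We turn to case (1) of Proposition \ref{cases}. Write $D=A$ and $\sigma=w$. Then $W/wH^0(N)$ has dimension one.

Let $L$ be $N$ minus the reduced zero divisor of $w$. By \eqref{flat} and \ref{bott}, $\nabla$ embeds $H^0(L)/wH^0(L-A)$ into $W/wH^0(N)$. So the sections of $\pi_*L$ generate a subsheaf of rank at most one. The same is then true for $K-2A\subset L$.

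Write $\pi_*K=\cO(-2)\oplus\bigoplus_{i=1}^3\cO(d_i)$. Then $\sum d_i=g-3$, $0\leq4d_i\leq2g-2$, and at most one $d_i$ exceeds $1$. So the $d_i$ are $1,1,g-5$, and $g\leq9$. In particular $h^0(2A)=3$, and $\cE=N\oplus A$ by \ref{cliff}.

Let $e$ span $H^0(K-(g-5)A)$ and let $j=g-6$. By Lemma \ref{chern}, the $N$-component of $dt$ is not in $eS^j$. We divide by $e$ as in \ref{div} and call this component $q$. Then for a suitable $p$,
$$
H^0(N)=S^j\oplus\langle p,q\rangle,\quad H^0(K)=S^{j+1}\oplus Pp\oplus Pq,\quad W=wH^0(N)+Pq .
$$

If $g=9$, then $e\nabla\tau\in H^0(K-2A)=eS^2$ for $\tau\in P$. So $\nabla(S^3)\subset S^4\cap W=wS^3$, contrary to Lemma \ref{poly}.

Thus $g=8$, $j=2$ and $e$ has two zeros. For all $\tau\in P$ we have $\nabla\tau\in H^0(N)$ and $\tau\nabla\tau\in W$. This forces
$$
\nabla\tau\in\lambda(\tau)q+wP
$$
for a linear form $\lambda$, and $\lambda\neq0$ by Lemma \ref{poly}. By \ref{bott}, $\nabla(ew^2)$ is not divisible by $ew^2$, so $\lambda(w)\neq0$. We choose $u$ in the kernel of $\lambda$, and rescale it so that $v(u)=aw$ for a scalar $a$.

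\subsection{The two conics}
Give $u,w,p,q$ the weights $1,1,2,2$. In its threefold scroll, $C$ is a complete intersection of two conic bundles \cite[\S6]{Sch}. Their weights add up to nine and there is no relation of weight three, so they are polynomials $Q_4,Q_5$ of weights $4,5$. They have no common zero on the line $w=q=0$ in the scroll, because $dt$ has no zeros.

We lift $\nabla$ to the polynomial ring. Its values lie in the ideal $(w,q)$. Write $\nabla Q_4$ and $\nabla Q_5$ as combinations of $Q_4,Q_5$ and restrict to $w=q=0$. We see that the coefficients lie in $(w,q)$ as well. After rescaling,
\begin{equation}\label{inv}
\nabla Q_4=0,\qquad\nabla Q_5=hQ_4,\qquad h\in(w,q).
\end{equation}

Let $V_4(p,q)$ and $uV_5(p,q)+wV(p,q)$ be the parts of $Q_4$ and $Q_5$ which are quadratic in $p,q$. Setting $u=w=0$ in \eqref{inv} shows that $V$ is a multiple of $V_4$, so we may assume $V=0$. The forms $V_4,V_5$ are coprime, since otherwise $C$ would contain a rational curve in $e=0$. So the zero divisor of $e$ on $C$ is the subscheme $e=u=V_4=0$.

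We examine the fibre $u=0$, along which $v$ is regular. Suppose that $u$ and $e$ vanish to orders $k\geq1$ and $l\geq0$ along $x=0$. The logarithmic derivative of the section $eu^2$ of $N$ gives
$$
(l+2k)\,v(x)/x=2aw/u+\mbox{holomorphic}.
$$
If $a=0$, then $v$ is tangent to the fibre. The section $w\nabla u-u\nabla w$ of $3A$ then lies in $uH^0(2A)\subset S^3$. But it involves the term $uq$. So $a\neq0$.

Hence $k=1$ at every point, and $V_4$ has distinct roots. At a zero of $e$ we take $x=u/w$ and get $v(x)=2a/3$. On the other hand $v(x)=a-x\,v(w)/w$. So $q$ has a pole at both zeros of $e$, which means that $q$ does not divide $V_4$.

\subsection{A normal form}
We can therefore replace $p,q$ by coordinates $Z_\pm$ of weight two such that, up to a scalar, $Q_4=Z_+Z_--f(u,w)$, and
$$
v(w)=(Z_++Z_-+bu^2)/w+b'u .
$$
Here we have rescaled $w$ to remove a term in $w$. Since $\nabla Z_\pm\in W$, each $v(Z_\pm)$ is a polynomial of weight two plus a scalar multiple of $uq/w$. Moreover $v(Q_4)$ is a scalar multiple of $Q_4$.

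Put $\partial'=w^{-1}\partial_w$ and $\delta=\partial_t+aw\partial_u+bu^2\partial'$. The terms of $v(Q_4)$ of degree two and one in $Z_\pm$ show that $v(Z_\pm)=\theta_\pm Z_\pm+\partial'f$ for scalars $\theta_\pm$, and that $\partial'f$ is a polynomial. Now \eqref{diver} gives $b'=0$. Changing the parameter $t$ and rescaling $Z_\pm$ accordingly, we arrange that $\theta_\pm=\pm\theta$. The remaining terms give $\delta f=0$. For $f=f_0u^4+f_2u^2w^2+f_3uw^3+f_4w^4$ this reads
\begin{equation}\label{f}
4af_0=-3bf_3,\quad\dot f_0=-2bf_2,\quad\dot f_2=-4bf_4,\quad\dot f_3=-2af_2,\quad\dot f_4=-af_3 .
\end{equation}

Modulo $Q_4$, write $Q_5=h_0+\sum_\pm(h_\pm Z_\pm+c_\pm uZ_\pm^2)$ with binary forms $h_0,h_\pm$. We compare coefficients in $v(Q_5)\equiv0$. Those of $Z_\pm^2$ give
$$
h_\pm=\gamma_\pm u^3+\mu_\pm uw^2-\tfrac13ac_\pm w^3,\qquad\mu_\pm=-\tfrac12(\dot c_\pm\pm2\theta c_\pm),
$$
with scalars $\gamma_\pm$. Those of $Z_\pm$ give
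\begin{equation}\label{Z1}
(\delta\pm\theta)h_\pm+2c_\pm u\,\partial'f+\partial'h_0=0 .
\end{equation}
The rest gives $\delta h_0+\partial'(fh_++fh_-)=0$. Let $r_0,r_3$ be the coefficients of $u^5,u^2w^3$ in $h_0$. The coefficient of $u^4w$ in the last equation is
\begin{equation}\label{Z0}
5ar_0+3br_3-af_0(c_++c_-)+3f_3(\gamma_++\gamma_-)=0 .
\end{equation}

We need one more relation. In $\cE=N\oplus A$, the $A$-component of $\varrho$ is $w\nabla u-u\nabla w$, and its $N$-component lies in $P\cdot W$ by \eqref{wron}. So modulo $w$, $\varrho\wedge dt$ is a non-zero multiple of $u(Z_++Z_-+bu^2)^2$. By adjunction it is also a multiple of the Jacobian $(Z_+\partial_{Z_+}-Z_-\partial_{Z_-})Q_5$. These polynomials agree modulo $Q_4,Q_5$. Hence there are scalars $k$ and $c\neq0$ with
\begin{equation}\label{jac}
(\pm2-k)c_\pm=c,\qquad(\pm1-k)\gamma_\pm=2bc,\qquad-kr_0=c(b^2+2f_0).
\end{equation}

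\subsection{Elimination}
Suppose $b=0$. Then $f_0=0$, so the point $w=Z_\pm=0$ lies on $Q_4$ and on the line $w=q=0$. Hence $r_0\neq0$. Now \eqref{jac} gives $k=\gamma_\pm=0$, and \eqref{Z0} gives $r_0=0$. So $b\neq0$, and $k^2\neq1,4$.

Put $d=c_+-c_-=4c/(4-k^2)$ and $m=(4-k^2)/(1-k^2)\neq1$. Then
$$
c_++c_-=kd/2,\qquad\gamma_+-\gamma_-=bdm,\qquad\gamma_++\gamma_-=kbdm .
$$
The coefficients of $u^2w$ in \eqref{Z1}, followed by \eqref{f} and \eqref{Z0}, give
\begin{gather*}
f_3=\tfrac16ab(1-3m),\qquad r_3=-\tfrac14abdmk,\qquad f_0=\tfrac18b^2(3m-1),\\
80\,r_0=b^2dk\,(24m^2+7m-1).
\end{gather*}
The last equation of \eqref{jac} becomes $(m-1)^2(6m+1)=0$. So
$$
m=-\tfrac16,\qquad k^2=\tfrac{25}7,\qquad f_3=\tfrac14ab,\qquad f_0=-\tfrac3{16}b^2 .
$$

Let $\alpha,\beta,\epsilon$ be the logarithmic derivatives of $a,b,d$, and let $\phi=k\theta$. From \eqref{f},
$$
f_2=\tfrac3{16}b\beta,\qquad\alpha=-\tfrac52\beta,\qquad f_4=-\tfrac3{64}(\dot\beta+\beta^2).
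$$
Subtract the two equations \eqref{Z1}. The coefficients of $w^3$ and $u^3$ give
$$
2\alpha+5\epsilon+4\phi=0,\qquad m(\beta+\epsilon+\phi)-(\epsilon+\phi)+\tfrac34\beta=0 .
$$
Hence $\phi=-\frac52\beta$ and $\epsilon=3\beta$. It follows that $\mu_+-\mu_-=-d\beta/4$ and $\theta(\mu_++\mu_-)=d\beta^2/8$. The coefficient of $uw^2$ then gives
$$
-\tfrac14(\dot\beta+3\beta^2)+\tfrac18\beta^2+8f_4=0,\qquad\mbox{so}\quad\dot\beta=-\tfrac85\beta^2,\quad f_4=\tfrac9{320}\beta^2 .
$$
The last equation of \eqref{f} now reads $a^2b=\frac9{25}\beta^3$. So $\beta\neq0$, and logarithmic differentiation gives $-4\beta=-\frac{24}5\beta$. This excludes case (1).

\section{Plane sextics of genus eight}\label{sextic}

\subsection{Two vector fields}
In case (2) of Proposition \ref{cases}, let $F=0$ be the sextic. Its adjoint ideal $I$ defines a scheme of length two, which spans a line $p=0$. We choose coordinates $x_i$ such that $p$ does not depend on $t$. The sextic has either two singular points of type $A_1$ or $A_2$, or one of type $A_3$ or $A_4$ with tangent line $p=0$.

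We have $H^0(N)=I_2$ and $dt=(s,\sigma)$, with a conic $s$ and a linear form $\sigma$. By Lemma \ref{chern}, $p\nmid s$. So $I=(p,s)$, and $W$ lies in the ideal $J=(s,\sigma p)$.

Both summands of $\cE$ have a Bott connection. Apply that of $D$ to the $x_i$, and that of $N$ to the $px_i$. By \eqref{flat} we get derivations $\partial_1,\partial_2$ of degree two of the polynomial ring. They preserve $(F)$, their coefficients lie in $J$, and $\partial_1t=s$, $\partial_2t=\sigma p$.

Consider the one-form
$$
\beta=\iota_{\Eu}\,\iota_{\partial_1}\iota_{\partial_2}(dt\wedge dx_0\wedge dx_1\wedge dx_2).
$$
Its coefficients lie in $J^2$, and along $F=0$ it is proportional to $dF$. The vertical field $s\partial_2-\sigma p\partial_1$ sends a function $\phi$ to $\pm p\,d\phi|_C$. So by the residue formula the factor is a non-zero scalar times $p$. As $\iota_{\Eu}\beta=0$, we get, up to a scalar,
$$
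\beta=p\,dF-F\,(6\,dp+V\,dt)
$$
with a linear form $V$.

\subsection{A first integral}
We claim that some point of $s=\sigma=0$ has $p\neq0$.

If not, $\sigma$ vanishes at a singular point. Take affine coordinates $x,p$ centred there. Give them weights $1,1$ if $I$ is reduced, and $1,2$ otherwise. The leading form $s_0$ of $s$ is not divisible by $p$, and $\sigma p$ has higher weight. Let $F_0$ be the leading form of $F$. Since $p\partial_pF-6F\in J^2$, the form $p\partial_pF_0-6F_0$ is a multiple of $s_0^2$.

If $I$ is reduced, or if $\sigma$ is proportional to $p$, then $p\partial_xF_0$ is also a multiple of $s_0^2$, so it vanishes. Then $F_0$ is a multiple of $p^2$, which is impossible. In the remaining case the line $\sigma=0$ is transversal to $p=0$ and meets the conic only at this point. Then $s_0$ is a multiple of $x^2$, whereas $F_0$ involves $p^2$. This proves the claim.

At such a point $F\neq0$, because $dt$ has no zeros on $C$. Both $\beta$ and $d\beta$ vanish there, and we compute
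$$
0=p\,d\beta=F\,(V\,dp-p\,dV)\wedge dt .
$$
So $V$ is a scalar multiple of $p$. After rescaling $F$ we have $V=0$. Then $\partial_1$ and $\partial_2$ kill the function $F/p^6$.

\subsection{The singular points}
Near a singular point, $\partial_1,\partial_2$ induce holomorphic vector fields $v_1,v_2$ which kill $F/p^6$, with $v_1t=s$ and $v_2t=\sigma p$. Up to a unit,
$$
Y=sv_2-\sigma pv_1
$$
is the vertical field whose contraction with the area form is the vertical part of $p\,dF-6F\,dp$.

We go through the singularities and the possible orders of contact with the line $p=0$. In each case there are weighted local coordinates $x,z$ such that the leading forms $F_0,p_0$ of $F,p$ appear, up to scalars, in the following table. The last column is the greatest common divisor $h$ of the two coefficients of $p_0\,dF_0-6F_0\,dp_0$.
$$
\begin{array}{llccc}
\hline
\mbox{type}&F_0&p_0&(\wt x,\wt z)&h\\ \hline
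A_1,A_2,A_4&z^i+x^j,\;(i,j)=(2,2),(3,2),(2,3),(2,5)&z&(i,j)&1\\
A_1,A_3&x^i(z+x^j),\quad i=1,2,\quad j>i&z&(1,j)&x^{i-1}\\
A_3&(z+x^2)(z+cx^2),\quad c\neq0,1&z&(1,2)&1\\
A_4&z^2+x^5&x^2&(2,5)&x\\ \hline
\end{array}
$$
Put $e=\wt F-\wt x-\wt z$, so that $\wt Y=\wt p+e$. In each row $\wt h\leq e$, and all elements of $I$ have weight greater than $e$.

Give $t$ weight zero. If $\wt v_i<\wt(v_it)$, the leading part of $v_i$ is vertical and kills $F_0/p_0^6$. It is then a multiple of $Y_0/h$, where $Y_0$ is the leading part of $Y$. So its weight is at least $\wt Y-e=\wt p$. In all cases, therefore, $\wt v_2\geq\wt p$ and $\wt v_1>e$. Thus both $sv_2$ and $\sigma pv_1$ have weight greater than $\wt p+e=\wt Y$, which is absurd.

This excludes the last case of Proposition \ref{cases} and completes the proof of Theorem \ref{main}. \qed

\end{document}
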